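\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.25in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tmix}{t_{\rm mix}}
\DeclareMathOperator{\Var}{Var}

\title{Cutoff for the subcritical zero-range process\\ in dimensions three and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the mixing time of the symmetric zero-range process at subcritical density, for arbitrary positive jump rates with a finite positive limit. The process has cutoff at an explicit time on tori of dimension at least three, on hypercubes and on regular expanders. The rates need not be monotone, so models with condensation are included. The proof uses weighted dissipation estimates resembling those for the Becker-D\"oring equations, a new spectral gap bound, and a discrete $H^{-1}$ norm.
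\end{abstract}

\noindent
{\bf Keywords:} Zero-range process, cutoff phenomenon, spectral gap, Becker-D\"oring equations.

\noindent
{\bf AMS Mathematics Subject Classification:} Primary: 60K35, 60J27. Secondary: 82C22.

\section{Introduction}

The zero-range process with $N$ particles on a set $V$ of $n\ge2$ sites is the Markov chain on $\Omega_N=\{\eta\in\mathbb N_0^V:\sum_x\eta_x=N\}$ with generator
\begin{equation}\label{generator}
Lh(\eta)=\sum_{x,y\in V}g(\eta_x)P(x,y)\bigl(h(\eta-e_x+e_y)-h(\eta)\bigr).
\end{equation}
Here $e_x$ denotes a single particle at $x$, and $P$ is a symmetric, irreducible stochastic matrix. A site holding $k$ particles emits one at rate $g(k)$, and that particle takes a step according to $P$. The model was introduced by Spitzer \cite{Spitzer}, and it describes closed queueing networks as well as condensation in mass transport. We consider rates with a finite positive limit, normalized to be $1$.

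Set $Q_0=1$ and $Q_k=1/(g(1)\cdots g(k))$. The process is reversible with respect to
\[
\pi(\eta)=Z_N^{-1}\prod_xQ_{\eta_x}.
\]
For $0\le z<1$ let $\nu_z(k)=Q_kz^k/Z(z)$ be the probability measure on $\mathbb N_0$ with fugacity $z$, and let $R(z)$ be its mean. The function $R$ is smooth and $R'>0$. We define
\[
\varrho_s=\lim_{z\uparrow1}R(z)\in(0,\infty],\qquad \Phi=R^{-1}:[0,\varrho_s)\to[0,1).
\]
Densities below $\varrho_s$ are called \emph{subcritical}. If $g$ is nondecreasing, every density is subcritical. For $g(k)=1+\alpha/k$ with $\alpha>2$ one has $\varrho_s=1/(\alpha-2)$, and above this density the excess mass condenses on one site \cite{GSS}.

Our aim is to find the asymptotics of the mixing time
\[
\tmix(\e)=\inf\Bigl\{t\ge0:\max_{\eta\in\Omega_N}\|e^{tL}(\eta,\cdot)-\pi\|_{TV}\le\e\Bigr\}
\]
as $n\to\infty$ at a fixed subcritical density. The process has \emph{cutoff} if the leading term does not depend on $\e\in(0,1)$.

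Early quantitative work concerned the spectral gap. Landim, Sethuraman and Varadhan \cite{LSV} found its order on lattice boxes for rates of linear growth, and Morris \cite{Morris} did so for constant rates. Hermon and Salez \cite{HS19} showed how to transfer gap estimates from the complete graph to other geometries.

Merle and Salez \cite{MS} proved cutoff on the complete graph for constant rates. Hermon and Salez \cite{HS20} extended this to bounded nondecreasing rates, and identified the mixing time as the time needed for the highest piles of particles to dissolve. Tran \cite{Tran} treated unbounded nondecreasing rates of sublinear growth, again on the complete graph. These works use both the mean-field geometry and the monotonicity of $g$. On the cycle, the constant-rate process describes the gaps in an exclusion process, for which cutoff is due to Lacoin \cite{Lacoin}.

To our knowledge, cutoff for bounded rates has remained open on tori of higher dimension, even for constant rates. For condensing rates it has remained open even on the complete graph. We settle the first question in dimensions three and higher, and the second at all subcritical densities.

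The geometry enters through two numbers. Let $G$ be the symmetric matrix that annihilates constants and inverts $I-P$ on vectors of mean zero, and put
\[
\tau=\|G\|_{\ell^2\to\ell^2},\qquad \kappa=\max_xG(x,x).
\]
For a single random walk, $\tau$ is the relaxation time and $n\kappa$ is the largest mean hitting time of a site from a uniform start. Our main result is the following.

\begin{theorem}\label{Thm:Cutoff}
Consider a sequence of processes \eqref{generator} with $n\to\infty$ and $N/n\to\varrho\in(0,\varrho_s)$. Assume that the rates satisfy \eqref{rates} and that the matrices $P$ satisfy \eqref{geometry} below. Then for every $\e\in(0,1)$,
\[
\tmix(\e)=(1+o(1))\,n\kappa\int_0^\varrho\frac{ds}{1-\Phi(s)}.
\]
\end{theorem}

The theorem applies to simple random walk on $(\mathbb Z/\ell\mathbb Z)^d$ for $d\ge3$. In that case $\kappa$ tends to the expected number $\kappa_d$ of visits of the walk on $\mathbb Z^d$ to its starting point. For constant rates this gives
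\[
\tmix(\e)\sim\kappa_d\Bigl(\varrho+\frac{\varrho^2}2\Bigr)\ell^d,
\]
whereas the spectral gap alone gives $O(\ell^{d+2})$. On the complete graph $\kappa\to1$, and we obtain the worst-case formula of \cite{HS20} without monotonicity. Tori of dimension one or two, and densities $\varrho\ge\varrho_s$, are not covered.

One step of the proof is a gap estimate that holds on every graph.

\begin{theorem}\label{Thm:Gap}
Assume \eqref{rates} and let $0<\varrho_1<\varrho_s$. There is $\lambda>0$, depending only on $g$ and $\varrho_1$, such that the spectral gap of $-L$ is at least $\lambda/\tau$ for every $P$ and all $1\le N\le\varrho_1n$.
\end{theorem}

Parts of our argument resemble the work of Murray and Pego \cite{MP} on the Becker-D\"oring equations. They observed that a monomer concentration below saturation makes the large-cluster dynamics dissipative in weighted $\ell^1$ norms. They combined this with the Hilbert space gap of Ca\~nizo and Lods \cite{CL}, treated the monomer concentration as a parameter in a linear problem, and interpolated. (They later studied a cutoff effect for the linearized equations \cite{MP2}.)

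We work with the $N$-particle generator, with the mean jump rate in place of the monomer concentration. A weighted dissipation estimate with that rate frozen replaces monotonicity and gives Theorem \ref{Thm:Gap}. A second one controls the highly occupied sites. Combining these with an entropy bound, we show that any law of relative entropy $o(n)$ mixes in time $o(n)$. The time needed to reach such a law is computed from the $H^{-1}$ norm of the configuration, a quantity familiar from hydrodynamic limits \cite{CY}.

\subsection{Assumptions and Preliminaries}

The rate function is fixed and satisfies
\begin{equation}\label{rates}
g(0)=0,\qquad g(k)>0\quad(k\ge1),\qquad\lim_{k\to\infty}g(k)=1.
\end{equation}
In Theorem \ref{Thm:Cutoff} we also assume that
\begin{equation}\label{geometry}
\kappa=O(1),\qquad\tau=o\bigl(n/(\log n)^8\bigr).
\end{equation}
This holds for tori with $d\ge3$, where $\tau=O(n^{2/d})$, for hypercubes, where $\tau=O(\log n)$ and $\kappa\to1$, and for regular expanders, where $\kappa\le\tau=O(1)$.

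Fix $\varrho_1<\varrho_s$, with $\varrho_1>\varrho$ in the setting of Theorem \ref{Thm:Cutoff}. We always have $N\le\varrho_1n$. Fix also $z_1\in(\Phi(\varrho_1),1)$ and $\beta>1$ with $\beta^4z_1<1$. Since $g(k)\ge\beta^{-1}$ for all large $k$,
\begin{equation}\label{geometric}
z^{k-j}Q_k/Q_j\le C\beta^{-2(k-j)}\qquad(0\le j\le k,\ 0\le z\le z_1).
\end{equation}
Positive constants $c,C$ depend on $g$ and these choices. In Sections \ref{Sec:Mixing} and \ref{Sec:Local} they may also depend on $\varrho$ and $\sup\kappa$. We take $n$ large, and all error terms are uniform in the configuration.

For $a\in\R^V$ let $\bar a$ be its mean, $|a|$ its Euclidean norm, and $\|a\|_*^2=a\cdot Ga$. The spectrum of $I-P$ lies in $[0,2]$, so
\begin{equation}\label{norms}
\tfrac12|a-\bar a|^2\le\|a\|_*^2\le\tau|a|^2,\qquad\|e_x\|_*^2\le\kappa .
\end{equation}
In particular $\tau\ge1/2$, $\kappa\ge1/4$ and $|G(x,y)|\le\kappa$.

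For $\zeta\in\Omega_{N-1}$ set $\hat\pi(\zeta)=Z_N^{-1}\prod_xQ_{\zeta_x}$. This is a multiple of the equilibrium measure with $N-1$ particles. For every site $x$ and function $F$,
\begin{equation}\label{shift}
\pi[g(\eta_x)F(\eta-e_x)]=\hat\pi[F].
\end{equation}
Given $h$ on $\Omega_N$, write $h_x(\zeta)=h(\zeta+e_x)$ and $\bar h=n^{-1}\sum_xh_x$. Let $L_0$ be the generator \eqref{generator} with $P\equiv1/n$. By \eqref{shift}, the Dirichlet forms of $L$ and $L_0$ are
\begin{align*}
\D(h)&=\frac12\sum_{x,y}P(x,y)\hat\pi[(h_x-h_y)^2],\\
\D_0(h)&=\frac1{2n}\sum_{x,y}\hat\pi[(h_x-h_y)^2]=\sum_x\hat\pi[(h_x-\bar h)^2].
\end{align*}
As in \cite{HS19}, one-particle inequalities can be applied for each $\zeta$ separately. We have $|a-\bar a|^2\le\tau\,a\cdot(I-P)a$. Also $a_x-\bar a=Ge_x\cdot(I-P)a$, so $(a_x-\bar a)^2\le\kappa\,a\cdot(I-P)a$ by Cauchy-Schwarz. Hence
\begin{equation}\label{comparison}
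\D_0(h)\le\tau\D(h),\qquad\hat\pi\Bigl[\max_x(h_x-\bar h)^2\Bigr]\le\kappa\D(h).
\end{equation}

\section{Dissipation Estimates and the Spectral Gap}\label{Sec:Gap}

This section proves Theorem \ref{Thm:Gap}. To a configuration $\eta$ we associate
\[
c_k=\frac1n\#\{x:\eta_x=k\},\qquad\bar g=\sum_kg(k)c_k,\qquad J_k=\bar g\,c_k-g(k+1)c_{k+1},
\]
and we write $|J|^2=\sum_{k\ge0}J_k^2$. The $J_k$ are fluxes of Becker-D\"oring type, with monomer concentration $\bar g$. We first show that the Dirichlet form controls them.

\begin{lemma}\label{Lem:Flux}
For every $h$ we have $n\,\pi[h^2|J|^2]\le C(\D_0(h)+\pi[h^2])$.
\end{lemma}

\begin{proof}
The sequences $(c_k)$ and $(J_k)$ are bounded in $\ell^1$, and change by $O(1/n)$ in $\ell^1$ when a particle is removed. Put $a_x(\zeta)=J_{\zeta_x}(\zeta)$. Then $\bar a=\sum_kc_kJ_k$ and $|a-\bar a|^2\le n\sum_kc_kJ_k^2\le n|J|^2$. Moreover,
\[
n|J(\eta)|^2=\sum_xg(\eta_x)\Bigl(\sum_kc_kJ_k-J_{\eta_x-1}\Bigr)(\eta)
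=\sum_xg(\eta_x)(\bar a-a_x)(\eta-e_x)+O(1).
\]
Multiply by $h^2$ and use \eqref{shift}. With $u_x=h_x-\bar h$ we have $h_x^2=\bar h^2+2\bar hu_x+u_x^2$, and the term $\bar h^2$ drops out because $\sum_x(\bar a-a_x)=0$. Therefore
\[
n\pi[h^2|J|^2]\le2\bigl(n\hat\pi[\bar h^2|J|^2]\bigr)^{1/2}\D_0(h)^{1/2}+C\D_0(h)+C\pi[h^2].
\]
Since $\bar h^2\le n^{-1}\sum_xh_x^2$, \eqref{shift} gives $\hat\pi[\bar h^2|J|^2]\le C\pi[h^2(|J|^2+n^{-2})]$. Young's inequality finishes the proof.
\end{proof}

Subcriticality enters through the next lemma.

\begin{lemma}\label{Lem:Saturation}
There is $c>0$ such that $|J|\ge c$ for every configuration with at most $\varrho_1n$ particles and $\bar g\ge z_1$.
\end{lemma}

\begin{proof}
Otherwise there are such configurations, with $n$ allowed to vary, along which $|J|\to0$, $\bar g\to z\ge z_1$, and every $c_k$ converges. Since $\sum_kkc_k\le\varrho_1$, the limit is a probability measure with mean at most $\varrho_1$. Its fluxes vanish, so it is proportional to $Q_kz^k$. Its density with respect to $\nu_{z_1}$ is then nondecreasing, and so its mean is at least $R(z_1)>\varrho_1$. This is a contradiction.
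\end{proof}

Next we freeze $\bar g$ at a value $s$. Inequality \eqref{weight} below says that the linear equations $\dot c_k=J_{k-1}-J_k$ contract differences of tail sums in $\ell^1(w)$. It is our counterpart of the dissipation estimates of \cite{MP}. Weights of this kind are classical for birth and death chains \cite{Chen}.

\begin{lemma}\label{Lem:Weight}
For each $z\in[0,z_1]$ there are $\lambda_z>0$, an open interval $I_z\ni z$, and weights $w_k$ with $w_k\beta^{-k}$ bounded above and below by positive constants, such that
\begin{equation}\label{weight}
s(w_k-w_{k+1})+g(k+1)w_k-g(k)w_{k-1}\ge\lambda_zw_k\qquad(k\ge0,\ s\in I_z).
\end{equation}
Here $g(0)w_{-1}$ is read as zero.
\end{lemma}

\begin{proof}
Let $\psi_k=\beta^k-\sum_j\beta^j\nu_z(j)$, and define
\[
w_k=\sum_{j>k}z^{j-k-1}\frac{Q_j}{Q_k}\psi_j .
\]
Since $\psi$ is strictly increasing and has mean zero under $\nu_z$, all $w_k$ are positive. (For $z=0$ the formula reads $w_k=(\beta^{k+1}-1)/g(k+1)$.) By \eqref{geometric}, $w_k\le C\beta^k$. For large $k$ all terms are positive, and the first is at least $c\beta^k$.

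The definition gives $g(k)w_{k-1}-zw_k=\psi_k$ for $k\ge1$. This also holds for $k=0$, because $\psi$ has mean zero. At $s=z$ the left side of \eqref{weight} is therefore $\psi_{k+1}-\psi_k=(\beta-1)\beta^k$. As $w_{k+1}/w_k$ is bounded, the inequality persists for $s$ near $z$.
\end{proof}

Write $g'(k)=g(k+1)-g(k)$. These increments may be negative, but the following form is still positive.

\begin{proposition}\label{Prop:Positive}
There is $\lambda>0$ such that, for all large $n$, all $0\le N\le\varrho_1n$, every site $x$ and every $u$ on $\Omega_N$,
\[
\D_0(u)+\pi[g'(\eta_x)u^2]\ge\lambda\pi[u^2].
\]
\end{proposition}

\begin{proof}
The case $N=0$ is trivial. Cover $[0,z_1]$ by finitely many intervals from Lemma \ref{Lem:Weight}, and let $3\lambda$ be the smallest of the corresponding $\lambda_z$.

1. Suppose that $u$ is supported in $\{\bar g\in I_z\}$ for one of these intervals. Reversibility and the inequality $(a-b)^2\ge(a^2/s-b^2/t)(s-t)$ for $s,t>0$ give
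\[
\D_0(u)\ge-\pi[u^2L_0F/F]\qquad\text{for every }F>0 .
\]
Take $F(\eta)=w_{\eta_x}$. With $k=\eta_x$,
\[
L_0F=\Bigl(\bar g-\frac{g(k)}n\Bigr)(w_{k+1}-w_k)+\Bigl(1-\frac1n\Bigr)g(k)(w_{k-1}-w_k).
\]
By \eqref{weight}, $-L_0F/F+g'(k)\ge3\lambda-C/n$ on the support of $u$. This proves the claim for such $u$, with constant $2\lambda$.

2. Suppose that $u$ is supported in $\{\bar g>z_1\}$. Lemmas \ref{Lem:Flux} and \ref{Lem:Saturation} give $\D_0(u)\ge(cn-1)\pi[u^2]$. Since $g'$ is bounded, the claim again holds with constant $2\lambda$.

3. For general $u$ we use IMS localization. Choose finitely many Lipschitz functions $\chi_i$ with $\sum_i\chi_i^2=1$ on $[0,\sup g]$, each supported in one of the chosen intervals or in $(z_1,\infty)$. Regard them as functions of $\eta$ through $\bar g$. If a tilde denotes the value after a jump, then
\[
\sum_i(\tilde\chi_i\tilde u-\chi_iu)^2=(\tilde u-u)^2+u\tilde u\sum_i(\tilde\chi_i-\chi_i)^2 .
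\]
A jump changes $\bar g$ by $O(1/n)$, and the total jump rate is $O(n)$. Hence $\sum_i\D_0(\chi_iu)\le\D_0(u)+Cn^{-1}\pi[u^2]$. Apply the first two steps to each $\chi_iu$ and sum.
\end{proof}

The proof of the gap now follows from a commutation identity of Bochner type. Such identities were used for particle systems in \cite{BCDP}, and the reduction to a one-site positivity statement is analogous to Helffer's method for spin systems \cite{Helffer}.

\begin{proof}[Proof of Theorem \ref{Thm:Gap}]
Let $-L_0h=\gamma h$ with $\gamma>0$. The functions $u_x=h_x-\bar h$ are not all zero, since $\D_0(h)>0$. Comparing the jump rates of $\zeta+e_x$ and $\zeta$, we find
\[
\gamma h_x=-L_0h_x+g'(\zeta_x)u_x\qquad\text{on }\Omega_{N-1}.
\]
Multiply by $u_x$ and sum over $x$. Because $\sum_xu_x=0$, we may replace $h_x$ by $u_x$ on both sides. Integrating and applying Proposition \ref{Prop:Positive} with $N-1$ particles gives
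\[
\gamma\sum_x\hat\pi[u_x^2]=\sum_x\hat\pi\bigl[-u_xL_0u_x+g'(\zeta_x)u_x^2\bigr]\ge\lambda\sum_x\hat\pi[u_x^2].
\]
Thus $\gamma\ge\lambda$ for large $n$. Only finitely many pairs $(n,N)$ remain, so after decreasing $\lambda$ we have in all cases
\begin{equation}\label{gap}
\lambda\Var_\pi(h)\le\D_0(h)\le\tau\D(h)\qquad\text{for every }h .
\end{equation}
The second inequality is \eqref{comparison}.
\end{proof}

\section{Mixing Time Estimates}\label{Sec:Mixing}

From now on the hypotheses of Theorem \ref{Thm:Cutoff} are in force. Put $\varrho_n=N/n$ and
\[
K=\Bigl\lceil\frac{2\log n}{\log\beta}\Bigr\rceil,\qquad m(\eta)=\sum_{k>K}kc_k,\qquad\omega(\eta)=K^2|J|+\frac1n .
\]
Thus $nm$ is the number of particles in piles higher than $K$. Note that $\beta^K\ge n^2$ and $\tau=o(n/K^8)$.

Let $b(s)=1-\Phi(\varrho_n-s)$ on $[0,\varrho_n]$, extended continuously by constants to $\R$. This function is nondecreasing, Lipschitz uniformly in $n$, and satisfies $1-z_1\le b\le1$. Define
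\[
\Theta(r)=\int_0^r\frac{ds}{b(s)},\qquad T_n=n\kappa\,\Theta(\varrho_n).
\]
Then $T_n$ is of order $n$, and we must show that $\tmix(\e)\sim T_n$.

We first show that when the fluxes are small, the remaining particles are close to equilibrium at density $\varrho_n-m$.

\begin{lemma}\label{Lem:Static}
Every configuration satisfies
\begin{align}
1-\bar g&=b(m)+O(\omega+m/K),\label{static1}\\
\sum_kg(k)(k-1-\varrho_n)c_k&=m\bigl(b(m)+o(1)\bigr)+O(\omega).\label{static2}
\end{align}
\end{lemma}

\begin{proof}
If $\bar g\ge z_1$, then $\omega\ge c$ by Lemma \ref{Lem:Saturation}. Both claims are then trivial, since the other terms are bounded.

Let $z=\bar g<z_1$. Solving the recursion $g(k+1)c_{k+1}=zc_k-J_k$ and using \eqref{geometric} gives
\[
c_k=c_0Q_kz^k-\sum_{j<k}z^{k-j-1}\frac{Q_k}{Q_j}J_j=c_0Q_kz^k+O(|J|).
\]
We have $\sum_{k>K}c_k\le m/K$ and $\sum_{k>K}kQ_kz^k\le Cn^{-2}$. Summing over $k\le K$ therefore shows that $c_0Z(z)=1+O(\omega+m/K)$, and hence
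\[
\sum_{k\le K}(1+k)|c_k-\nu_z(k)|\le C(\omega+m/K).
\]
In particular $R(z)=\varrho_n-m+O(\omega+m/K)$. Since $\Phi$ is Lipschitz on $[0,R(z_1)]$, this proves \eqref{static1}.

Next, $g(k)\nu_z(k)=z\nu_z(k-1)$ implies $\sum_kg(k)(k-1-\varrho_n)\nu_z(k)=z(R(z)-\varrho_n)$. So the terms with $k\le K$ in \eqref{static2} sum to $-zm+O(\omega+m/K)$. Those with $k>K$ sum to $m(1+o(1))$ by \eqref{rates}. Now use \eqref{static1}.
\end{proof}

As in the entropy method of \cite{GPV}, the error $\omega$ is small on average in time. Write $H(\mu|\pi)$ for relative entropy and let $\nu=\nu_{\Phi(\varrho_n)}$. The measure $\pi$ is $\nu^{\otimes V}$ conditioned on $\Omega_N$, and $\Phi(\varrho_n)$ is bounded away from zero. Thus
\begin{equation}\label{product}
\pi\ge\nu^{\otimes V}\ \text{ on }\Omega_N,\qquad\log\frac1{\nu(k)}\le C(1+k).
\end{equation}

\begin{lemma}\label{Lem:Time}
Let $f_t\pi$ be the law of the process at time $t$. For any initial law and any $T\le2T_n$,
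\[
\int_0^\infty\D_0(\sqrt{f_t})\,dt\le Cn\tau,\qquad\E\int_0^T\omega\,dt\le CK^2\sqrt{\tau T}=o(n/K^2).
\]
\end{lemma}

\begin{proof}
By \eqref{product}, the initial entropy is at most $Cn$. The standard inequality $\frac d{dt}H(f_t\pi|\pi)\le-4\D(\sqrt{f_t})$ and \eqref{comparison} give the first bound. Lemma \ref{Lem:Flux} then gives $\E\int_0^T|J|^2dt\le C\tau$, and the second bound follows by Cauchy-Schwarz.
\end{proof}

For a function $F$ on $\Omega_N$ put
\[
\Gamma F(\eta)=\sum_{x,y}g(\eta_x)P(x,y)\bigl(F(\eta-e_x+e_y)-F(\eta)\bigr)^2 .
\]
The martingale $F(\eta(t))-F(\eta(0))-\int_0^tLF\,ds$ has variance $\E\int_0^t\Gamma F\,ds$. Also $|L\phi(F)-\phi'(F)LF|\le\frac12{\rm Lip}(\phi')\,\Gamma F$, where the Lipschitz constant is taken on an interval containing the values of $F$ before and after a jump.

Our Lyapunov function is a corrected $H^{-1}$ norm. With $d_x=G(x,x)$, define
\[
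Y(\eta)=\|\eta\|_*^2+\sum_x(\kappa-d_x)\eta_x\ge0,\qquad r(\eta)=\frac1n\sqrt{Y(\eta)/\kappa}.
\]

\begin{lemma}\label{Lem:Y}
The jumps of $Y$ are $O(n)$, and $\Gamma Y\le Cn^2$. Furthermore,
\begin{align}
r&\le m+o(K^{-3}),\label{rm}\\
LY&=-2n\bigl[m(b(m)+o(1))+O(\omega)\bigr].\label{LY}
\end{align}
\end{lemma}

\begin{proof}
Let $U=G\eta$, so that $|U_x|\le\kappa N$ and $(I-P)U=\eta-\varrho_n$. A jump from $x$ to $y$ changes $Y$ by
\[
2(U_y-U_x)+\|e_y-e_x\|_*^2+d_x-d_y=2(U_y-U_x)+2\bigl(G(x,x)-G(y,x)\bigr).
\]
This is $O(n)$. Since $\sum_{x,y}P(x,y)(U_y-U_x)^2=2\|\eta\|_*^2\le2\kappa N^2$, we get $\Gamma Y\le Cn^2$. The diagonal entries of $(I-P)G$ equal $1-1/n$, so
\[
LY=-2\sum_xg(\eta_x)\Bigl(\eta_x-\varrho_n-1+\frac1n\Bigr).
\]
Thus \eqref{LY} follows from \eqref{static2}. Finally, split $\eta$ into the piles higher than $K$ and the rest. By \eqref{norms},
\[
\sqrt Y\le\sqrt\kappa\,nm+K\sqrt{\tau n}+\sqrt{\kappa N},
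\]
which gives \eqref{rm}.
\end{proof}

We need one more result, concerning laws of small entropy. Its proof occupies Section \ref{Sec:Local}.

\begin{theorem}\label{Thm:Local}
Let $\mu=h^2\pi$ be a probability measure, with $h\ge0$. Then:
\begin{enumerate}
\item[(a)] $H(\mu|\pi)\le CK^5(\D_0(h)+1)+CKn\,\mu[m]$.
\item[(b)] For each $\e>0$ there is $C_\e$ such that $\|\mu e^{tL}-\pi\|_{TV}\le\e$ whenever $t\ge C_\e(H(\mu|\pi)+K^6\tau)$.
\end{enumerate}
In addition, $\pi(m>0)\le C/n$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{Thm:Cutoff}]
Fix $\theta,\e\in(0,1)$. We write $o_P(n)$ for a random variable whose ratio to $n$ tends to zero in probability, uniformly over the initial states considered.

1. We show that the process reaches $\{r\le K^{-2}\}$ by time $T=(1+\theta)T_n$ with probability $1-o(1)$, from any initial state. Let $W=n\kappa\Theta(r)$, and write $W=\phi(Y)$. Then
\[
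\phi'(Y)=\frac1{2nr\,b(r)}.
\]
If $r>K^{-2}$, then $r>K^{-2}/2$ after one jump. In this range $\phi'\le CK^2/n$ and ${\rm Lip}(\phi')\le CK^6/n^3$. By \eqref{rm} we also have $m\ge(1-o(1))r$ and $b(m)\ge b(r)-o(1)$. Lemma \ref{Lem:Y} therefore gives
\[
LW\le-1+o(1)+CK^2\omega,\qquad\Gamma W\le CK^4\qquad\text{on }\{r>K^{-2}\}.
\]
Let $\sigma$ be the hitting time of $\{r\le K^{-2}\}$. Initially $W\le T_n+o(n)$, by \eqref{rm}. The martingale of $W$ stopped at $\sigma\wedge T$ has variance $O(nK^4)$. Using Lemma \ref{Lem:Time}, we obtain
\[
0\le W(\eta(\sigma\wedge T))\le T_n-\sigma\wedge T+o_P(n).
\]
Hence $\sigma<T$ with probability $1-o(1)$.

2. Now start from any state with $r\le K^{-2}$, so that $Y\le Cn^2/K^4$. Let $s=n/K^2$. Integrate \eqref{LY} over $[0,s]$, and use $Y\ge0$ and Lemma \ref{Lem:Time}. This yields
\[
\frac1s\int_0^s\E m\,dt\le\frac C{K^2}+CK^2\sqrt{\tau/s}=o(1/K).
\]
Entropy decreases in time. Averaging Theorem \ref{Thm:Local}(a) over $[0,s]$ and using Lemma \ref{Lem:Time} again, we find
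\[
H(f_s\pi|\pi)\le CK^5\Bigl(\frac{n\tau}s+1\Bigr)+o(n)=o(n).
\]
By Theorem \ref{Thm:Local}(b), the law of the process is within $\e/2$ of $\pi$ from a time $o(n)$ onward, uniformly over such initial states. Step 1 and the strong Markov property give $\tmix(\e)\le(1+\theta)T_n+o(n)$.

3. For the lower bound, choose a site $v$ with $d_v=\kappa$ and start from $Ne_v$. Now let $T=(1-\theta)T_n$, and let $\sigma$ be the minimum of $T$ and the first time at which $\eta_v\le K$. Put
\[
X=\frac{(G\eta)_v}{n\kappa},\qquad
Y^\circ=Y-n^2\kappa X^2=\|\eta-nXe_v\|_*^2+\sum_x(\kappa-d_x)\eta_x\ge0 .
\]
Initially $X=\varrho_n$ and $Y^\circ=0$. By Cauchy-Schwarz and \eqref{rm}, $|X|\le r\le m+o(1)$. Since $\sum_{x,y}P(x,y)(G(v,y)-G(v,x))^2=2\kappa$, we have $\Gamma X\le Cn^{-2}$. Before time $\sigma$, \eqref{rates} and \eqref{static1} give
\begin{equation}\label{LX}
n\kappa\,LX=\bar g-g(\eta_v)=-b(m)+o(1)+O(\omega).
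\end{equation}
Combining this with \eqref{LY} and $m-X\ge-o(1)$, we obtain
\[
LY^\circ=-2n\bigl[(m-X)b(m)+o(1)+O(\omega)\bigr]\le-cn|m-X|+o(n)+Cn\omega .
\]
By Lemma \ref{Lem:Time}, it follows that
\begin{equation}\label{onepile}
\E Y^\circ(\eta(\sigma))=o(n^2),\qquad\E\int_0^\sigma|m-X|\,dt=o(n).
\end{equation}

4. Before time $\sigma$, \eqref{LX} also gives
\[
L\bigl(n\kappa\Theta(X)\bigr)=-1+o(1)+O(|m-X|+\omega),\qquad\Gamma\bigl(n\kappa\Theta(X)\bigr)\le C .
\]
By \eqref{onepile} and Lemma \ref{Lem:Time},
\[
n\kappa\Theta(X(\eta(\sigma)))=T_n-\sigma+o_P(n)\ge\theta T_n+o_P(n).
\]
So $X(\eta(\sigma))\ge c\theta$ with probability $1-o(1)$. The vector $\eta-nXe_v$ has bounded mean, so \eqref{norms} gives $|\eta_v-nX|\le\sqrt{2Y^\circ}+C$. At time $\sigma$ this is $o_P(n)$, by \eqref{onepile}. Thus with probability $1-o(1)$ we have $\eta_v(\sigma)>K$, which forces $\sigma=T$ and $m(\eta(T))>0$.

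Since $\pi(m>0)\to0$, the distance to equilibrium at time $(1-\theta)T_n$ tends to $1$. As $\theta$ is arbitrary, the theorem follows.
\end{proof}

\section{Entropy Bounds and Local Mixing}\label{Sec:Local}

It remains to prove Theorem \ref{Thm:Local}. We first bound the entropy, with an error due to the piles higher than $K$. We then remove those piles by a dissipation estimate with exponential weights.

\subsection{Entropy bounds}

Let $z=\Phi(\varrho_n)$, so that $\nu=\nu_z$. For a finitely supported probability measure $q$ on $\mathbb N_0$, put
\[
I(q)=\sum_{k\ge0}\Bigl(\sqrt{g(k+1)q_{k+1}}-\sqrt{zq_k}\Bigr)^2 .
\]
Note that $I(q)\le C$ for every $q$.

\begin{lemma}\label{Lem:OneSite}
We have $H(q|\nu)\le CKI(q)+C\sum_{k>K}kq_k+Cn^{-2}$.
\end{lemma}

\begin{proof}
Solve for $\sqrt{q_k}$ in terms of $\sqrt{q_0}$ and the differences appearing in $I(q)$, as in Lemma \ref{Lem:Static}. By \eqref{geometric} and Young's convolution inequality, $\sqrt q$ lies within $CI(q)^{1/2}$ in $\ell^2$ of a nonnegative multiple of $\sqrt\nu$. Both $\sqrt q$ and $\sqrt\nu$ are unit vectors, so
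\[
\sum_k\bigl(\sqrt{q_k}-\sqrt{\nu(k)}\bigr)^2\le CI(q).
\]
The elementary inequality $a\log a-a+1\le C(\sqrt a-1)^2(1+\log_+a)$ and \eqref{product} give
\[
H(q|\nu)\le C\sum_k(1+k)\bigl(\sqrt{q_k}-\sqrt{\nu(k)}\bigr)^2 .
\]
Split this sum at $K$, and use $\sum_{k>K}k\nu(k)\le Cn^{-2}$.
\end{proof}

We apply this to one site at a time, as in the martingale method of Lu and Yau \cite{LY}. The sites not yet revealed serve as a reservoir.

\begin{proof}[Proof of Theorem \ref{Thm:Local}(a)]
Label the sites $1,\dots,n$. Let $q^i$ be the conditional law of $\eta_i$ under $\mu$ given $\eta_1,\dots,\eta_{i-1}$. By \eqref{product}, the chain rule for entropy and Lemma \ref{Lem:OneSite},
\begin{equation}\label{chain}
H(\mu|\pi)\le\sum_{i=1}^n\mu[H(q^i|\nu)]\le CK\sum_{i<n}\mu[I(q^i)]+Cn\mu[m]+CK .
\end{equation}

Fix $i<n$ and put $\gamma_i=(n-i)^{-1}\sum_{j>i}g(\eta_j)$. Let $A$ range over the events that prescribe the first $i$ coordinates, regarded as subsets of $\Omega_N$ or of $\Omega_{N-1}$. By \eqref{shift},
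\[
\mu[I(q^i)]=\sum_A\Bigl(\hat\pi[\one_Ah_i^2]^{1/2}-(z\mu(A))^{1/2}\Bigr)^2,\qquad
\mu[\one_A\gamma_i]=\frac1{n-i}\sum_{j>i}\hat\pi[\one_Ah_j^2].
\]
Add and subtract $\mu[\one_A\gamma_i]^{1/2}$ in each term, and apply the reverse triangle inequality in $L^2$ to both differences. Since $(\sqrt{\gamma_i}-\sqrt z)^2\le(\gamma_i-z)^2/z$, we get
\[
\mu[I(q^i)]\le\frac2{n-i}\sum_{j>i}\hat\pi[(h_i-h_j)^2]+C\mu[(\gamma_i-z)^2].
\]

Now average over all labellings. The first term becomes $4\D_0(h)/(n-1)$. For fixed $\eta$, the variable $\gamma_i$ is the mean of a sample drawn without replacement. Its expectation is $\bar g$ and its variance is at most $C/(n-i)$. So the average of $\sum_{i<n}\mu[I(q^i)]$ is at most
\[
4\D_0(h)+Cn\mu[(\bar g-z)^2]+C\log n .
\]
By \eqref{static1}, $|\bar g-z|\le C(m+\omega)$. As $m$ is bounded, Lemma \ref{Lem:Flux} gives
\[
n\mu[(\bar g-z)^2]\le Cn\mu[m]+CK^4(\D_0(h)+1).
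\]
Inserting these bounds in the average of \eqref{chain} proves the claim.
\end{proof}

\subsection{Mixing from laws of small entropy}

Define the weights
\[
p_x(\eta)=\frac{\beta^{\eta_x}}{n^2+\sum_y\beta^{\eta_y}},\qquad p=\sum_xp_x\le1 .
\]
Since $\beta^K\ge n^2$, we have $p\ge1/2$ whenever $m>0$. The next estimate rests on a mechanism similar to that in \cite{MP}. A high pile emits particles at a rate close to $1$, while the mean rate is at most $z_1<1$ unless the fluxes are large.

\begin{lemma}\label{Lem:High}
If $\pi[h^2]=1$, then $\pi[ph^2]\le C\D(h)+C/n$.
\end{lemma}

\begin{proof}
Multiply the inequality $h_x^2\le\beta\bar h^2+C(h_x-\bar h)^2$ by $p_x(\zeta)$, sum over $x$, and integrate. By \eqref{comparison} and $\bar h^2\le n^{-1}\sum_yh_y^2$,
\[
\sum_x\hat\pi[p_xh_x^2]\le\frac\beta n\sum_y\hat\pi[p\,h_y^2]+C\D(h).
\]
Removing a particle changes each $p_x$ by a factor between $\beta^{-1}$ and $\beta$. Hence \eqref{shift} gives
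\[
\beta^{-1}\pi\Bigl[h^2\sum_xg(\eta_x)p_x\Bigr]\le\beta^2\pi[h^2\bar g\,p]+C\D(h).
\]
Sites with $g(\eta_x)<\beta^{-1}$ have bounded occupancy, and together contribute $O(1/n)$ to $p$. Thus $\sum_xg(\eta_x)p_x\ge\beta^{-1}p-C/n$. On the other hand, $\bar g\,p\le z_1p+C|J|^2$ by Lemma \ref{Lem:Saturation}. Using Lemma \ref{Lem:Flux}, we obtain
\[
(\beta^{-2}-\beta^2z_1)\,\pi[ph^2]\le C\D(h)+\frac Cn(\D_0(h)+1).
\]
The coefficient on the left is positive, and $\D_0\le\tau\D\le n\D$.
\end{proof}

Taking $h=1$ gives $\pi(m>0)\le2\pi[p]\le C/n$, which is the last assertion of Theorem \ref{Thm:Local}. We now combine the dissipation estimate with the entropy bound and the spectral gap.

\begin{proposition}\label{Prop:Profile}
Let $s\ge\log2$, and let $h\ge0$ satisfy $\pi(h>0)\le e^{-s}$. Then
\[
\D(h)\ge c\min\Bigl\{1,\frac s{K^5\tau}\Bigr\}\pi[h^2].
\]
\end{proposition}

\begin{proof}
Normalize $\pi[h^2]=1$. We may assume that $\D(h)$ is below a small fixed constant, so that $\pi[ph^2]\le1/8$ by Lemma \ref{Lem:High}. Let $\chi=(1-2p)_+$. Then $m=0$ on the support of $\chi$, and $\pi[\chi^2h^2]\ge1-4\pi[ph^2]\ge1/2$.

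A jump from $x$ to $y$ changes $\chi$ by at most $C(p_x+p_y)$, and $n^{-1}\sum_{x,y}(p_x+p_y)^2\le4$. It follows that $\D_0(\chi h)\le2\D_0(h)+C$.

The probability measure proportional to $\chi^2h^2\pi$ has entropy at least $s$, by Jensen's inequality. Theorem \ref{Thm:Local}(a) therefore gives $s\le CK^5(\D_0(h)+1)$. Finally, $\Var_\pi(h)\ge1-\pi(h>0)\ge1/2$, so \eqref{gap} gives $\D_0(h)+1\le C\tau\D(h)$. This proves the proposition.
\end{proof}

The last step is the spectral profile argument of Goel, Montenegro and Tetali \cite{GMT}, preceded by a truncation of the density as in \cite{Salez}.

\begin{proof}[Proof of Theorem \ref{Thm:Local}(b)]
We may assume $\e<1$. Let $a=2(H(\mu|\pi)+1)/\e$. Since $\mu[\log_+h^2]\le H(\mu|\pi)+1$, we have $\mu(h^2>e^a)\le\e/2$. Conditioning $\mu$ on $\{h^2\le e^a\}$ changes it by at most $\e/2$ in total variation, and produces a density $f_0\le2e^a$.

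Let $f_t=e^{tL}f_0$ and $y(t)=\pi[f_t^2]$, so that $y(0)\le2e^a$ and $y'=-2\D(f_t)$. The function $u=(f_t-y/4)_+$ satisfies
\[
\pi(u>0)\le4/y,\qquad\pi[u^2]\ge y/2,\qquad\D(u)\le\D(f_t).
\]
While $y\ge16$, Proposition \ref{Prop:Profile} applies to $u$ with $s=\frac12\log y$, and gives
\[
(\log y)'\le-c\min\Bigl\{1,\frac{\log y}{K^5\tau}\Bigr\}.
\]
Since $\log(K^5\tau)\le CK$, we have $y\le16$ after a time $C(a+K^6\tau)$. By \eqref{gap}, a further time $C_\e\tau$ reduces $\Var_\pi(f_t)$ to at most $\e^2$. Then $\|f_t\pi-\pi\|_{TV}\le\e/2$, which completes the proof.
\end{proof}

\end{document}
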